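\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{conjecture}[theorem]{Conjecture}

\def\R{{\mathbb R}}\def\Z{{\mathbb Z}}\def\N{{\mathbb N}}
\def\T{{\mathbb T}}\def\E{{\mathbb E}}
\def\cE{{\mathcal E}}\def\cA{{\mathcal A}}\def\cB{{\mathcal B}}
\def\m{{\mathfrak m}}
\def\Dec{\operatorname{Dec}}

\begin{document}

\title{Decoupling for the paraboloid without epsilon loss}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the $l^2$ decoupling constant of the paraboloid in $\R^n$ up to a bounded factor, for each $n\ge 2$ and each $p\ge2$ other than the critical index $\frac{2(n+1)}{n-1}$, where a loss is known to be unavoidable. In particular, the constant is independent of the scale in the whole subcritical range. This proves Bourgain's subcritical discrete restriction conjecture in all dimensions, for both rational and irrational tori.
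\end{abstract}
\maketitle

\section{The loss in the decoupling inequality}

For $n\ge 2$ let
$$P^{n-1}=\{(\xi,|\xi|^2):\xi\in[0,1)^{n-1}\},\qquad p_n=\frac{2(n+1)}{n-1}.$$
Given $\delta\in4^{-\N}$, partition $[0,1)^{n-1}$ into cubes $\theta$ of side $\delta^{1/2}$. Let $\Dec(\delta,p)$ be the best constant in
$$\Big\|\sum_\theta f_\theta\Big\|_{L^p(\R^n)}\le \Dec(\delta,p)\Big(\sum_\theta\|f_\theta\|_{L^p(\R^n)}^2\Big)^{1/2},$$
where $\widehat{f_\theta}$ is supported in $\{(\xi,\xi_n):\xi\in\theta,\ |\xi_n-|\xi|^2|\le\delta\}$. Testing with one cap, and with a bump function on every cap, shows that
$$\Dec(\delta,p)\gtrsim \Gamma(\delta,p):=1+\delta^{-\frac{n-1}4+\frac{n+1}{2p}}.$$

Inequalities of this type originate with Wolff \cite{Wo}. The matching upper bound, up to a factor $\delta^{-\epsilon}$, was proved by Bourgain \cite{Bo2} for $p\le\frac{2n}{n-1}$, by Demeter \cite{De} for $p>\frac{2(n+2)}{n-1}$, and then in general.

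\begin{theorem}[Bourgain, Demeter, \cite{BD}]\label{thm:BD}
For $p\ge2$ and $\epsilon>0$ we have $\Dec(\delta,p)\lesssim_\epsilon\delta^{-\epsilon}\Gamma(\delta,p)$.
\end{theorem}

Some loss is needed at $p=p_n$, since the major arcs of the Weyl sums give $\Dec(\delta,p_n)\gtrsim(\log\frac1\delta)^{1/p_n}$, as in \cite{Bo1}. There is no such obstruction for other $p$.

\begin{conjecture}\label{conj}
If $p\ge2$ and $p\ne p_n$ then $\Dec(\delta,p)\sim\Gamma(\delta,p)$.
\end{conjecture}

For exponential sums over the integer paraboloid this was conjectured by Bourgain \cite{Bo1}. The subcritical problem for arbitrary separated frequencies is raised in \cite[Section 1]{De}.

The case $n=2$ is now understood. Guth, Maldague and Wang \cite{GMW} reduced the critical loss to a power of the logarithm. Deng, Fan, Guo, Guo and Luo \cite{DFGGL} proved a weak $L^6$ estimate on the circle and deduced Bourgain's conjecture for $n=2$; the sharp strong $L^6$ estimate was also found by Li and Yung \cite{LY}. Du \cite{Du} then proved a weak $L^6$ decoupling estimate for the real parabola, and obtained $\Dec(\delta,p)\lesssim1$ for $p<6$.

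Much less is known for $n\ge3$. In the lattice case the circle method removes the supercritical loss, see \cite{Bo1}, \cite{BD} and Killip and Vi\c{s}an \cite{KV}. For $n=3$ there are critical lattice estimates with logarithmic loss, due to Herr and Kwak \cite{HK} for the square torus and to Wang and Xiong \cite{WX} for irrational rectangular tori. Bourgain's subcritical conjecture is listed as open for $n\ge3$ in \cite{WX}.

\section{New results}

We prove Conjecture \ref{conj} in all dimensions.

\begin{theorem}\label{thm:main}
Let $n\ge2$. Then
\begin{align*}
\Dec(\delta,p)&\le C_{n,p}&&\text{if }\ 2\le p<\tfrac{2(n+1)}{n-1},\\
\Dec(\delta,p)&\le C_{n,p}\,\delta^{-\frac{n-1}4+\frac{n+1}{2p}}&&\text{if }\ p>\tfrac{2(n+1)}{n-1}.
\end{align*}
The same holds if the Fourier supports are enlarged by a fixed factor.
\end{theorem}

Thus the main theorem of \cite{De} holds with $\epsilon=0$ in the entire supercritical range. Write $e(a)=e^{2\pi ia}$. Multiplying an exponential sum by a bump function whose Fourier transform is supported in $B(0,1/R)$, we get the following.

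\begin{theorem}\label{thm:disc}
Let $\Lambda\subset P^{n-1}$ be $\delta^{1/2}$-separated, let $B_R$ be a ball of radius $R\gtrsim\delta^{-1}$ and let $2\le p\neq p_n$. Then
$$\Big(\frac1{|B_R|}\int_{B_R}\Big|\sum_{\zeta\in\Lambda}a_\zeta e(\zeta\cdot z)\Big|^pdz\Big)^{1/p}\lesssim\Gamma(\delta,p)\|a\|_{l^2}.$$
\end{theorem}

This contains Bourgain's subcritical conjecture, on every flat torus.

\begin{theorem}
Let $Q$ be a positive definite quadratic form on $\R^{n-1}$, let $2\le p<p_n$ and let $I$ be an interval with $|I|\ge1$. Then
$$\Big\|\sum_{k\in\Z^{n-1}}a_ke(k\cdot x+tQ(k))\Big\|_{L^p(\T^{n-1}\times I)}\lesssim_{Q}|I|^{1/p}\|a\|_{l^2}.$$
\end{theorem}
\begin{proof}
Write $Q(k)=|Bk|^2$. We may assume that $a_k=0$ unless $|Bk|\le N/4$, for some large $N$. In the variables $y=N(B^{T})^{-1}x$, $s=N^2t$ the frequencies become $(Bk/N,|Bk/N|^2)$. They are $\gtrsim_Q1/N$ separated, and a Galilean transformation moves them to $P^{n-1}$. By periodicity in $x$, the $L^p$ average over $\T^{n-1}\times I$ is controlled by the one over a ball of radius $\sim N^2|I|$. Now use Theorem \ref{thm:disc}.
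\end{proof}

There is also a consequence at the critical index. Interpolating the subcritical estimate with the trivial one for $p=\infty$ shows that if only $m$ of the $f_\theta$ are nonzero, then the decoupling constant at $p_n$ is $O_\epsilon(m^\epsilon)$, uniformly in $\delta$. Hence for an arbitrary finite $\Lambda\subset P^{n-1}$ and large $R$, the critical constant in Theorem \ref{thm:disc} is $O_\epsilon(|\Lambda|^\epsilon)$. For $n=2$ such bounds are due to Cushman, Demeter and Wu \cite{CDW1}, \cite{CDW2}. The one for exponential sums with $n=3$ is in \cite{De}.

The proof of the subcritical estimate is by induction on the dimension. We measure a family of caps by the number $M$ of hyperplanes needed to meet all of them, and first show that decoupling costs $O(M^\epsilon)$, regardless of $\delta$. We then stop at a scale where no hyperplane meets more than a fraction $M^{-c}$ of the mass. At this scale the high frequency part of the square function is smaller by a power of $M$, and this pays for the factor $M^\epsilon$.

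Several ingredients are borrowed. The weighted inequality on which we induct is a relative of the refined decoupling in \cite{GIOW}. The dichotomy between one dominant term and several significant ones is from \cite{BG}. Lemma \ref{lem:avg} is a form of the velocity averaging lemma \cite{GLPS}, used in the spirit of the high-low method \cite{GSW}, \cite{GMW}. Lemma \ref{lem:bil} extends a bilinear step of Li \cite{Li}. Proposition \ref{prop:doubling} uses the ball inflation and iteration of \cite{BD}, \cite{BD2}. Section \ref{s:super} is inspired by Wolff's localization \cite{Wo}. Apart from textbook results, the only theorem we quote is Guth's endpoint multilinear Kakeya inequality.

\section{Configurations and weights}\label{s:conf}

From now on $d=n-1$, $p=2r$, $r_d=1+\frac2d$ and $r_0=\infty$, so that $p_n=2r_d$. We omit the trivial cases $p=2,\infty$. Points of $\R^n$ are written $z=(x,t)$. The spectrum of a function is the support of its Fourier transform.

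All side lengths are powers of two. An $\ell$-cube is a dyadic cube $\tau\subset[0,1)^d$ of side $\ell$, and $c_\tau$ is its center. For $\ell'\le\ell$ put
$$T_{\tau,\ell'}(x,t)=\big(\ell'(x+2tc_\tau),\,\ell\ell't\big),\qquad T_\tau=T_{\tau,\ell},\qquad v_\tau=(-2c_\tau,1).$$
Fix $A\ge1$. A Schwartz function is \emph{adapted} to $\tau$ if its spectrum lies in
$$\{(\xi,\xi_n):|\xi-c_\tau|\le A\ell,\ |\xi_n-|\xi|^2|\le A\ell^2\}.$$
A positive function $h$ is \emph{$T$-regular} if $h(z+y)\le A(1+|Ty|)^Ah(z)$. A \emph{$\tau$-weight} is a $T_\tau$-regular function. Sums, minima, averages of translates, products and real powers preserve regularity, the last two with a larger $A$.

We will enlarge $A$ a bounded number of times without comment. Implicit constants may depend on $A$ and on fixed exponents and parameters. They never depend on the scales, on the functions, or on the quantities called $J,K,M,\Lambda,\eta$ unless these have been fixed. \emph{Constants $c,C>0$ occurring in exponents never depend on $A$.}

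Fix a Schwartz function $\psi>0$ on $\R^n$ with spectrum in the unit ball and $\sum_{k\in\Z^n}\psi(\cdot-k)=1$. A $T$-regular function is comparable to its convolution with $|\det T|\,\psi\circ T$, which we call its \emph{band-limited version}.

We use local orthogonality in the following form. Let $B$ be an ellipsoid centered at $0$ in a subspace $H\subset\R^n$. Say that $h$ is essentially constant along $B$ if $h(z+y)\lesssim(1+|y|_B)^{O(1)}h(z)$ for $y\in H$. If the spectra of functions $\phi_i$, projected to $H$ and thickened by the dual of $B$, have bounded overlap, then for such $h$
\begin{equation}\label{orth}
\int h\Big|\sum_i\phi_i\Big|^2\lesssim\sum_i\int h|\phi_i|^2 .
\end{equation}
The integrals are over a translate of $H$, or over $\R^n$. This is Plancherel's theorem, applied after multiplying by translates of a band-limited bump adapted to $B$.

\begin{definition}
A configuration consists of a family $\Theta$ of $\sigma$-cubes, called leaves, masses $w_\theta>0$ with $\sum w_\theta\le1$, functions $u_\theta$ adapted to $\theta$, and $\theta$-weights $V_\theta$.
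\end{definition}

Let $r>1$ and $0\le\beta<1-\frac1r$. Each $S\subset\Theta$ is again a configuration. We write
$$w_S=\sum_{\theta\in S}w_\theta,\quad f_S=\sum_{\theta\in S}\sqrt{w_\theta}\,u_\theta,\quad G_S=\sum_{\theta\in S}w_\theta V_\theta,\quad Y_S=|f_S|^2G_S^{-\beta},$$
and drop the subscript when $S=\Theta$. For $\sigma\le\ell\le1$ let $\theta^\ell$ be the $\ell$-cube containing $\theta$, let $\Theta_\ell=\{\theta^\ell:\theta\in\Theta\}$, and put $\E_\ell a_\tau=\sum_{\tau\in\Theta_\ell}w_\tau a_\tau$. Here a cube is identified with the set of its leaves. Define
$$u_\tau=\frac{f_\tau}{\sqrt{w_\tau}},\quad V_\tau=\frac{G_\tau}{w_\tau},\quad F_\tau=|u_\tau|^2*\omega_\tau,\quad X_\tau=F_\tau V_\tau^{-\beta},\quad \cE(\ell)=\E_\ell\int X_\tau^r,$$
where $\omega_\tau=|\det T_\tau|(1+|T_\tau\cdot|)^{-E}$ and $E$ is large in terms of $A$. After a small perturbation we may assume that no $u_\tau$ vanishes identically. Then $F_\tau$ is a $\tau$-weight, $|u_\tau|^2\lesssim F_\tau$, and $\int X_\tau^r\sim\int(|u_\tau|^2V_\tau^{-\beta})^r$. A superscript $S$, as in $\cE^S(\ell)$ or $\E^S_\ell X_\tau$, means that all objects are computed from $S$ alone.

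For $\tau\in\Theta_\ell$ and $\sigma\le\ell'\le\ell$ let
$$F_{\tau,\ell'}=w_\tau^{-1}\sum_{\tau'\in\Theta_{\ell'},\,\tau'\subset\tau}w_{\tau'}F_{\tau'}.$$
Since $|T_{\tau'}y|\lesssim|T_{\tau,\ell'}y|$, the function $F_{\tau,\ell'}$ is $T_{\tau,\ell'}$-regular, and $V_\tau$ is $T_{\tau,\sigma}$-regular. From \eqref{orth} and $\omega_\tau*\omega_{\tau'}\lesssim\omega_{\tau'}$ we get, for each rapidly decreasing $\varphi\ge0$ on $\R^d$,
\begin{equation}\label{low}
\int F_\tau(x-y/\ell',t)\varphi(y)\,dy\lesssim F_{\tau,\ell'}(x,t).
\end{equation}

The \emph{constant} of a family $\Theta$ is the smallest $D$ such that
$$\int Y^r\le D\,\cE(\sigma)$$
for all configurations with leaves in $\Theta$. It is finite and depends on $r,\beta,A$. For $\beta=0$ we call it the unweighted constant. Choosing $w_\theta$ proportional to $\|f_\theta\|_{2r}^2$ shows that the unweighted constant controls the $2r$-th power of the $l^2$ decoupling constant of $\Theta$.

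The data $(w_\tau,u_\tau,V_\tau)_{\tau\in\Theta_\ell}$ form a configuration with the same $f$ and $G$. Also, parabolic rescaling turns the leaves inside $\tau$, with masses $w_\theta/w_\tau$, into a configuration $\Theta^\tau$ with \emph{the same} $A$. So if $\Theta_\ell$ has constant at most $D'$ and each $\Theta^\tau$, $\tau\in\Theta_\ell$, has constant at most $D''$, then
\begin{equation}\label{mult}
\int Y^r\lesssim D'\cE(\ell),\qquad\cE(\ell)\lesssim D''\cE(\sigma).
\end{equation}
If $\Theta$ has constant at most $D$, then dividing the masses by $w_S$ gives
\begin{equation}\label{small}
\int Y_S^r\le w_S^{\,r(1-\beta)-1}D\,\cE^S(\sigma),
\end{equation}
and the exponent of $w_S$ is positive. Finally, let $S_j\subset\Theta$ be disjoint, with masses $w_j$ and $V_j=G_{S_j}/w_j$. Since $1\le\frac1{1-\beta}<r$, H\"older's inequality gives, for $a_j\ge0$,
\begin{equation}\label{hold}
\begin{split}
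G^{-\beta}\sum w_ja_jV_j^\beta&\le\Big(\sum w_ja_j^{\frac1{1-\beta}}\Big)^{1-\beta}\\
&\le\Big(\sum w_ja_j\Big)^c\Big(\sum w_ja_j^r\Big)^{\frac{1-c}r}\le\Big(\sum w_ja_j^r\Big)^{\frac1r}.
\end{split}
\end{equation}

\section{A weighted reformulation of the problem}

The subcritical part of Theorem \ref{thm:main} is the case $V_\theta=1$ of the next result.

\begin{theorem}\label{thm:weighted}
If $1<r<r_d$ and $0<\beta<1-\frac1r$, then $\int Y^r\lesssim\cE(\sigma)$ for every configuration.
\end{theorem}

Until the end of Section \ref{s:final} we fix $d\ge1$ and, if $d\ge2$, assume this theorem in dimension $d-1$. The hypothesis enters only through the following lemma. Note that $r_{d-1}>r_d$.

\begin{lemma}\label{lem:slab}
Let $1<r<r_{d-1}$ and $0\le\beta<1-\frac1r$. A family of $\sigma$-cubes lying within $O(\sigma)$ of a hyperplane of $\R^d$ has constant $O(1)$.
\end{lemma}
\begin{proof}
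If $d=1$ there are $O(1)$ leaves. If $d\ge2$, a rotation and a Galilean transformation take the hyperplane to $\xi_d=0$. Each leaf $\theta$ is now within $O(\sigma)$ of a dyadic cube $\theta'\subset\R^{d-1}$ of side $\sigma$. After splitting into $O(1)$ families, the $\theta'$ are distinct and lie in one dyadic unit cube. For each fixed $x_d$, the restriction of $u_\theta$ is adapted to $\theta'$ and that of $V_\theta$ is a $\theta'$-weight. Apply the induction hypothesis and integrate in $x_d$.
\end{proof}

For a finitely supported positive measure $\pi$ on the affine hyperplanes of $\R^d$, let $\pi(\tau)$ be the measure of the set of hyperplanes meeting $\tau$.

\begin{definition}
A family of cubes has complexity at most $M$ if there is $\pi$ with total mass at most $M$ such that $\pi(\theta)\ge1$ for each cube $\theta$ in the family.
\end{definition}

Complexity is invariant under rescaling, and does not increase when passing to a subfamily or to $\Theta_\ell$. The leaves inside $\tau$ have complexity at most $\pi(\tau)$, while the $\ell$-cubes with $\pi(\tau)\ge M/K$ have complexity at most $K$.

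Write $f=\int f^H\,d\pi(H)$, with $f^H=\sum_{\theta\cap H\ne\emptyset}\pi(\theta)^{-1}\sqrt{w_\theta}u_\theta$. Lemma \ref{lem:slab} and the triangle inequality give
\begin{equation}\label{crude}
\int Y^r\lesssim M^{2r}\cE(\sigma)\qquad(1<r<r_{d-1}).
\end{equation}

Now fix $r,\beta$ as in Theorem \ref{thm:weighted}.

\begin{definition}
Let $\alpha>0$. We say that $W(\alpha)$ holds if, for each $A$, the families of complexity at most $M$ have constant $O(M^\alpha)$. We say that $U(\alpha)$ holds if the same is true of their unweighted constant.
\end{definition}

Clearly $W(\alpha)$ implies $U(\alpha)$, and $W(2r)$ holds by \eqref{crude}. The exponent is lowered by alternating two propositions.

\begin{proposition}\label{prop:A}
$U(\alpha)$ implies $W(\alpha')$ for each $\alpha'>\alpha$.
\end{proposition}

\begin{proposition}\label{prop:B}
For each $\alpha_0>0$ there is $c>0$ such that $W(\alpha)$ implies $U(\alpha-c)$ whenever $\alpha_0\le\alpha\le2r$.
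\end{proposition}

They are proved in Sections \ref{s:A}--\ref{s:B}. Together they show that
\begin{equation}\label{Meps}
W(\epsilon)\text{ holds for each }\epsilon>0,\ 1<r<r_d,\ 0<\beta<1-\tfrac1r.
\end{equation}
Theorem \ref{thm:weighted} is deduced from this in Section \ref{s:final}.

\section{Three tools}

The first lemma explains the role of the weights: they allow us to compare $Y$ pointwise with a low moment of the $X_\tau$. The value $\beta=0$ is allowed in it.

\begin{lemma}\label{lem:moment}
Let $0<\gamma\le1$, $0<\beta'<1-\frac1r-\beta$ and $r_1=r/(1-\gamma\beta')$. Let $D_1$ be the constant of $\Theta_\ell$ for the exponents $r_1$, $\beta+\beta'$. Put $h=(\E_\ell X_\tau^\gamma)^{1/\gamma}$. Then
$$\int_{\{Y>\Lambda h\}}Y^r\lesssim\Lambda^{r-r_1}D_1\cE(\ell).$$
\end{lemma}
\begin{proof}
Use the weights $V'_\tau=(V_\tau^\beta X_\tau^{\gamma\beta'})^{1/(\beta+\beta')}$. By H\"older, $(\E_\ell V_\tau')^{\beta+\beta'}\le G^\beta h^{\gamma\beta'}$. Since $\gamma\beta'r_1=r_1-r$,
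$$\int Y^r(Y/h)^{r_1-r}=\int(Yh^{-\gamma\beta'})^{r_1}\lesssim D_1\E_\ell\int X_\tau^{(1-\gamma\beta')r_1}=D_1\cE(\ell).\qedhere$$
\end{proof}

Take $\gamma_0=\min(1,r-1)$ and $\beta'$ so small that $r_1<r_{d-1}$. By \eqref{crude}, if $\Theta_\ell$ has complexity at most $K$ then for each $\Lambda\ge1$
\begin{equation}\label{point}
Y\le(K\Lambda)^C(\E_\ell X_\tau^{\gamma_0})^{1/\gamma_0}\quad\text{outside a set on which }\int Y^r\lesssim\Lambda^{-1}\cE(\ell).
\end{equation}

Call a configuration \emph{$\eta$-spread at scale $\rho$} if the $\rho$-cubes meeting any one hyperplane have total mass at most $\eta$. Each slab of thickness $O(\rho)$ then carries mass $O(\eta)$. Removing the offending hyperplanes one at a time gives a splitting
\begin{equation}\label{greedy}
\Theta=S'\cup S'',\qquad S'_\rho\text{ has complexity at most }1/\eta,\quad S''\text{ is $\eta$-spread at scale }\rho.
\end{equation}

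Let $P_{\ell'}$ be the Fourier multiplier $\widehat\varphi(\xi/\ell')$, acting in $x$, where $\widehat\varphi\in C_c^\infty(\R^d)$ equals $1$ on the unit ball.

\begin{lemma}\label{lem:avg}
Assume that the configuration is $\eta$-spread at scale $\rho\ge\ell$. For $\tau\in\Theta_\ell$ let $\Phi_\tau$ have spectrum in
\begin{equation}\label{cone}
\{|\xi_n-2c_\tau\cdot\xi|\le A\rho(|\xi|+\ell')\}.
\end{equation}
Then $\|\E_\ell(1-P_{\ell'})\Phi_\tau\|_r^r\lesssim\eta^c\,\E_\ell\|\Phi_\tau\|_r^r$ for $1<r<\infty$, with $c=1$ when $r=2$.
\end{lemma}
\begin{proof}
Let $\chi\in C_c^\infty(\R)$ equal $1$ on $[-2A,2A]$. On $\Phi_\tau$, the operator $1-P_{\ell'}$ agrees with the multiplier
$$m_\tau=(1-\widehat\varphi(\xi/\ell'))\,\chi\Big(\frac{\xi_n-2c_\tau\cdot\xi}{\rho|\xi|}\Big).$$
In the coordinates $(\xi,(\xi_n-2c_\tau\cdot\xi)/\rho)$ this satisfies Mikhlin's condition uniformly. So $(\Phi_\tau)\mapsto\E_\ell m_\tau(D)\Phi_\tau$ is bounded from $L^q(w\times dz)$ to $L^q$ for $1<q<\infty$. At a fixed frequency, $m_\tau\neq0$ confines $c_\tau$ to a slab of thickness $O(\rho)$. Thus $\E_\ell|m_\tau|^2\lesssim\eta$, and the norm is $O(\eta^{1/2})$ for $q=2$. Interpolate.
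\end{proof}

The identity $|\xi|^2-|\xi'|^2=(\xi-\xi')\cdot(\xi+\xi')$ shows that $F_\tau$ has spectrum in \eqref{cone} whenever $\rho\ge\ell\ge\ell'\ge\sigma$. So does its product with the band-limited version of a $T_{\tau,\ell'}$-regular function.

Different parts of $\Theta$ may reach a given complexity at very different scales, and we cannot afford to pigeonhole the scale. The third lemma gets around this. We say that $D\ge1$ \emph{controls} a configuration if $\cE(\sigma)\le1$ and $\Theta^\tau$ has constant at most $D$ for every cube $\tau$, including $[0,1)^d$. In this case $\cE^S(\ell)\lesssim D$ for all $S$ and $\ell$.

\begin{lemma}\label{lem:scale}
Let $D$ control the configuration. Assign to each leaf a side $t_\theta\in[\sigma,1]$, and assume that $\{\theta^\ell:t_\theta\le\ell\}$ has complexity at most $K$ for each $\ell$. For each $\ell$ split $\{\theta:t_\theta\ge\ell\}$ into two families $S'(\ell)$ and $S''(\ell)$. Then
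$$\int Y^r\le\frac D2+O\Big(1+\max_{\ell,\ S\subset S'(\ell)}\int Y_S^r+K^C\max_{\ell,\ S\subset S''(\ell)}\int(\E_\ell^SX_\tau)^r\Big).$$
\end{lemma}
\begin{proof}
Order the leaves so that $t_\theta$ increases. Cut them into $O(J)$ consecutive groups $S_a$, each of which has mass at most $1/J$ or is a single leaf. Bounding all terms of $f=\sum f_{S_a}$ except the largest by the second largest, we get
\begin{equation}\label{bn}
\int Y^r\lesssim\sum_a\int Y_{S_a}^r+J^{2r}\sum_{a<b}\int\min(|f_{S_a}|,|f_{S_b}|)^{2r}G^{-\beta r}.
\end{equation}
By \eqref{small} the first sum is $O(1+J^{-c}D)$. Fix $J$ so that it contributes at most $D/4+O(1)$.

Given $a<b$, choose $\ell$ with $t_\theta\le\ell$ on $S_a$ and $t_\theta\ge\ell$ on $S_b$. Put $S'=S_b\cap S'(\ell)$ and $S=S_b\cap S''(\ell)$. The corresponding integral in \eqref{bn} is $\lesssim\int Y_{S'}^r+\int\min(Y_{S_a},Y_S)^r$. By \eqref{point} for $S_a$,
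$$\int\min(Y_{S_a},Y_S)^r\lesssim\Lambda^{-1}D+(K\Lambda)^C\int h^{r-1}Y_S,\qquad h=(\E_\ell^{S_a}X_\tau^{\gamma_0})^{1/\gamma_0}.$$
Both $h$ and $G_S$ are essentially constant along balls of radius $1/\ell$, and $\int h^r\lesssim D$. By \eqref{orth}, \eqref{hold} and H\"older,
$$\int h^{r-1}Y_S\lesssim\int h^{r-1}G_S^{-\beta}\,\E_\ell^S(X_\tau V_\tau^\beta)\lesssim D^{1-c}\Big(\int(\E_\ell^SX_\tau)^r\Big)^c.$$
Fix $\Lambda$ large in terms of $J$, and use Young's inequality.
\end{proof}

\section{Localization of the weights}\label{s:A}

Here we prove Proposition \ref{prop:A}. Decoupling into $\ell$-cubes takes place on balls of radius $\ell^{-2}$, and the weights are essentially constant on these if $\ell^2\ge\sigma$. If $\ell^2<\sigma$, two distant cubes can instead be decoupled all the way to the leaves at once.

\begin{lemma}\label{lem:bil}
If $\tau,\tau'\in\Theta_\ell$ and $\varrho:=|c_\tau-c_{\tau'}|\ge\ell^2/\sigma$, then
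$$\int X_\tau^{r-1}X_{\tau'}\lesssim\|X_\tau\|_r^{r-1}\Big(\sum_{\theta\subset\tau'}\frac{w_\theta}{w_{\tau'}}\int X_\theta^r\Big)^{1/r}.$$
\end{lemma}
\begin{proof}
Note that $\varrho\ge\ell$. Let $v=v_\tau/(\sigma\varrho)$. Then $|T_\tau v|+|T_{\tau',\sigma}v|\lesssim1$. So $h=X_\tau^{r-1}V_{\tau'}^{-\beta}$ is essentially constant along $[-v,v]$, and the same is true of $h*\omega_{\tau'}$. On the spectrum of $u_\theta$, $\theta\subset\tau'$, we have
$$(\xi,\xi_n)\cdot v_\tau=|c_\theta-c_\tau|^2-|c_\tau|^2+O(\sigma\varrho).$$
Let $S_j$ consist of the leaves $\theta\subset\tau'$ with $j\sigma\varrho\le|c_\theta-c_\tau|^2<(j+1)\sigma\varrho$. Normalize the masses inside $\tau'$ so that $w_{\tau'}=1$. By \eqref{orth} along $[-v,v]$, H\"older and the regularity of $V_{\tau'}$,
$$\int X_\tau^{r-1}X_{\tau'}=\int(h*\omega_{\tau'})|u_{\tau'}|^2\lesssim\int(h*\omega_{\tau'})\sum_j|f_{S_j}|^2\lesssim\|X_\tau\|_r^{r-1}\Big\|V_{\tau'}^{-\beta}\sum_j|f_{S_j}|^2\Big\|_r.$$
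Now $|c_\theta-c_\tau|^2=\varrho^2+2(c_{\tau'}-c_\tau)\cdot(c_\theta-c_{\tau'})+O(\ell^2)$ and $\ell^2\le\sigma\varrho$. Hence $S_j$ lies within $O(\sigma)$ of a hyperplane. Apply \eqref{hold} with $a_j=w_{S_j}^{\beta-1}Y_{S_j}$. Lemma \ref{lem:slab} and \eqref{small} give $w_{S_j}\int a_j^r\lesssim\cE^{S_j}(\sigma)$, and it remains to sum in $j$.
\end{proof}

\begin{lemma}\label{lem:loc}
Assume $U(\alpha)$. Let $D$ control the configuration and let $\Theta_\ell$ have complexity at most $K$. Then for each $\epsilon>0$
$$\int Y^r\lesssim K^\alpha\cE(\ell)+\epsilon D+C_{K,\epsilon},$$
with implicit constant independent of $\epsilon$.
\end{lemma}
\begin{proof}
Assume first that $\ell^2\ge\sigma$. Let $\psi_k(z)=\psi(\ell^2z-k)$, $k\in\Z^n$. Then $u_\tau\psi_k$ is adapted to $\tau$, so
$$\|f\psi_k\|_{2r}^2\lesssim K^{\alpha/r}\E_\ell\|u_\tau\psi_k\|_{2r}^2.$$
Multiply by $G(\ell^{-2}k)^{-\beta}$, use \eqref{hold}, raise to the power $r$ and sum in $k$. Since the weights are essentially constant along balls of radius $\ell^{-2}$, this gives $\int Y^r\lesssim K^\alpha\cE(\ell)$.

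Now let $\rho=\ell^2/\sigma<1$. The previous case applies to $\Theta^Q$ for each $\rho$-cube $Q$. Thus
$$\sum_Q\int Y_Q^r\lesssim K^\alpha\cE(\ell).$$
Splitting into $2^d$ families, we may assume that the cubes $Q\in\Theta_\rho$ are $\rho$-separated. Collect them into $O(J)$ groups $S_a$, each of which has mass at most $1/J$ or is a single $Q$, and use \eqref{bn}. The first sum there is $\lesssim K^\alpha\cE(\ell)+J^{-c}D$. For $a\ne b$, we use \eqref{point} for both groups and then Lemma \ref{lem:bil}:
\begin{align*}
\int\min(Y_{S_a},Y_{S_b})^r&\lesssim\Lambda^{-1}D+(K\Lambda)^C\int\E_\ell^{S_a}X_\tau^{r-1}\;\E_\ell^{S_b}X_{\tau'}\\
&\lesssim\Lambda^{-1}D+(K\Lambda)^CD^{1-1/r}.
\end{align*}
Choose $J$, then $\Lambda$, in terms of $\epsilon$, and apply Young's inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:A}]
Fix $A$ and $\sigma_0>0$. Let $D_*\ge1$ be the smallest number such that each family with $\sigma\ge\sigma_0$ and complexity at most $M$ has constant at most $D_*M^{\alpha'}$, for all $M\geq 1$. It is finite. Consider such a configuration with $\cE(\sigma)=1$. It is controlled by $D=D_*M^{\alpha'}$, and we may assume $\pi([0,1)^d)=M$.

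Let $K$ and $C_1$ be large. Let $t_\theta$ be the smallest $\ell\ge\sigma$ with $\pi(\theta^\ell)\ge M/K$. Apply Lemma \ref{lem:scale}, placing $\theta$ in $S''(\ell)$ when $\pi(\theta^\ell)\le M/K^{C_1}$. For $S\subset S''(\ell)$,
$$\int(\E^S_\ell X_\tau)^r\le\cE^S(\ell)\lesssim K^{-\alpha'C_1}D.$$
Fix $C_1$ so that $\alpha'C_1\ge C+1$, with $C$ as in Lemma \ref{lem:scale}.

Let $S\subset S'(\ell)$. If $\ell=\sigma$ then $S$ has complexity at most $K^{C_1}$, so $\int Y_S^r\le C_K$ by \eqref{crude}. Let $\ell>\sigma$. Split $S$ into $O(\log K)$ classes on which $\pi(\theta^\ell)\sim M/K'$, with $1\le K'\le K^{C_1}$. The $\ell$-cubes of a class have complexity $O(K')$. Since $\pi(\theta^{\ell/2})<M/K$, the leaves of the class inside an $\ell$-cube have complexity $O(M/\max(K,K'))$. By Lemma \ref{lem:loc} the class contributes
$$\lesssim (K')^\alpha\max(K,K')^{-\alpha'}D+\epsilon D+C_{K,\epsilon}\le (K^{\alpha-\alpha'}+\epsilon)D+C_{K,\epsilon}.$$
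With $\epsilon=1/K$ and $K$ large we conclude that $\int Y^r\le\frac34D+O(1)$. Hence $D_*\le\frac34D_*+O(1)$, uniformly in $\sigma_0$.
\end{proof}

\section{Gaining a power along a chain of scales}

In this section and the next we assume $W(\alpha)$, with $\alpha_0\le\alpha\le2r$, and $c,C$ may depend on $\alpha_0$. We estimate unweighted constants, so $Y=|f|^2$ and $X_\tau=F_\tau$, and we normalize $\cE(\sigma)\le1$. The letter $\beta$ is reserved for the exponent in $W(\alpha)$. The number $K$ is large and $0<\Delta<1$.

\begin{definition}
A family $\Theta$ is a chain of length $L$ if there are sides $1=\ell_0\ge\ell_1\ge\dots\ge\ell_L=\sigma$ such that, for $i<i'$, the cubes of $\Theta_{\ell_{i'}}$ inside any one $\ell_i$-cube have complexity at most $K^{i'-i+\Delta}$.
\end{definition}

We want to beat the bound $K^{\alpha L}$ for long chains. The ratios $\ell_{i-1}/\ell_i$ may be arbitrarily large compared to $K$. If they do not grow fast we use the following endpoint form of the inequality of Bennett, Carbery and Tao \cite{BCT}. It follows from the statement for unit tubes in \cite{Gu} by scaling and approximation.

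\begin{theorem}[Guth, \cite{Gu}]\label{thm:guth}
For $1\le i\le n$ let $h_{i,k}\ge0$ be finitely many functions on $\R^n$. Assume that $h_{i,k}$ is constant in a direction $v_{i,k}$ within a small angle $c_n$ of the $i$-th coordinate axis. Then
$$\int_{\R^n}\prod_i\Big(\sum_kh_{i,k}\Big)^{1/d}\lesssim\prod_i\Big(\sum_k\int_{v_{i,k}^\perp}h_{i,k}\Big)^{1/d}.$$
\end{theorem}

\begin{proposition}\label{prop:doubling}
There are $j\ge3$ and $c>0$ such that each chain of length $m=2^{j-1}$ with $\ell_1/\ell_m\le(\ell_1/\ell_2)^{2^j}$ satisfies
$$\int|f|^{2r}\lesssim K^{\alpha(m+2\Delta)-c}.$$
\end{proposition}
\begin{proof}
Write $\rho=\ell_1$, $\ell=\ell_2$ and $\eta=K^{-1/2}$. By \eqref{mult}, the family $S'$ in \eqref{greedy} contributes $O(K^{\alpha(m-\frac12+\Delta)})$. So we may assume that the configuration is $\eta$-spread at scale $\rho$. Note that $\cE(\ell')\lesssim K^{\alpha(m-2+\Delta)}$ for all $\ell'\le\ell$.

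\emph{Step 1: many cubes are significant.} Fix $r_2\in(r,r_{d-1})$. For $r\le r_1\le r_2$, the constant of $\Theta_\ell$ for the exponents $r_1,\beta$ is
$$\lesssim K^{\alpha(2+\Delta)+C_2(r_1-r)}.$$
To see this, interpolate between $W(\alpha)$ at $r$ and \eqref{crude} at $r_2$. For given weights, the Riesz--Thorin theorem applies to the operator $(\phi_\tau)\mapsto G^{-\beta/2}\sum\sqrt{w_\tau}\,\mathcal K_\tau*(V_\tau^{\beta/2}\phi_\tau)$, where $\widehat{\mathcal K_\tau}$ is a bump function equal to $1$ on the spectra of functions adapted to $\tau$.

Apply Lemma \ref{lem:moment} with $(0,\beta)$ in place of $(\beta,\beta')$, with $\Lambda=K^{C_2+1}$, and with a fixed $\gamma\le\frac1{4(C_2+1)}$ so small that $r_1\le r_2$. Outside a set contributing $O(K^{\alpha(m+2\Delta)-(r_1-r)})$ we have
$$|f|^2\le\Lambda(\E_\ell F_\tau^\gamma)^{1/\gamma}\le\Lambda(\E_\rho F_{\tau,\ell}^\gamma)^{1/\gamma}.$$
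Let $y(z)\ge0$ be the smallest number such that the $\rho$-cubes with $F_{\tau,\ell}(z)>y(z)$ have mass at most $C_3\eta$, where $C_3$ is large. By Cauchy--Schwarz,
$$\E_\rho F_{\tau,\ell}^\gamma\le y^\gamma+(C_3\eta)^{1/2}(\E_\ell F_\tau^r)^{\gamma/r}.$$
Since $\Lambda\eta^{1/(2\gamma)}\le1$, the second term contributes $O(\cE(\ell))$. It remains to bound $\Lambda^r\int y^r$.

Call $\rho$-cubes $\tau_1,\dots,\tau_n$ transverse if each center is at distance at least $C_0\rho$ from the affine span of the others, where $C_0=C_0(d)$ is large. If $y(z)>0$, the cubes with $F_{\tau,\ell}(z)\ge y(z)$ have mass $\mu>C_3\eta$. The nontransverse tuples among them have product mass $O(\eta\mu^{n-1})$, which is at most $\mu^n/2$. Therefore
\begin{equation}\label{multilin}
y^r\lesssim\eta^{-n}\sum_{\text{transverse}}\ \prod_{i=1}^nw_{\tau_i}F_{\tau_i,\ell}^{r/n}.
\end{equation}

\emph{Step 2: ball inflation in an affine frame.} Fix a transverse tuple. For $\sigma\le\ell'\le\ell$ let $\E^i$ be the average over the $\ell'$-cubes $\tau\subset\tau_i$, with masses $w_\tau/w_{\tau_i}$. Put
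$$\cA(\ell')=\sup\int\prod_i(\E^i\phi_\tau)^{r/n},\qquad\cB(\ell')=\sum_i\E^i\int F_\tau^r.$$
In the supremum, each $\phi_\tau$ is the convolution of $F_\tau$ with an arbitrary probability measure. Clearly $\cA\le\cB$. Let $q=\max(1,rd/n)$ and define $\kappa$ by $\frac1q=1-\kappa+\frac\kappa r$. Then
$$\kappa=\max\Big(0,\,1-\frac1{d(r-1)}\Big)<\frac12,$$
because $r<r_d$. We claim that, uniformly over transverse tuples,
\begin{equation}\label{inflate}
\cA(\ell')\lesssim\cA(\ell'')^{1-\kappa}\cB(\ell')^\kappa,\qquad\ell''=\max(\sigma,(\ell')^2/\rho).
\end{equation}

Let $\Pi=\{\sum s_iv_{\tau_i}:|s_i|\le(\ell')^{-2}\}$. The barycentric coordinates $\lambda_i$ relative to the centers $c_{\tau_i}$ have gradient at most $1/(C_0\rho)$, and $(-2\xi,1)=\sum\lambda_i(\xi)v_{\tau_i}$. This has two consequences. In the basis $(v_{\tau_i})$, the vectors $v_\tau$ with $\tau\subset\tau_i$ are within $O(1/C_0)$ of the $i$-th basis vector. Also, $\Pi$ contains a ball in the $x$ variables of radius $\sim\rho(\ell')^{-2}\ge1/\ell''$.

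Fix $z_0$, and let $|\phi|_q$ be the normalized $L^q$ norm on $z_0+3\Pi$. As $\phi_\tau$ is a $\tau$-weight, for $z\in z_0+\Pi$
$$\phi_\tau(z)^q\lesssim(\ell')^2\int_\R(\phi_\tau^q1_{z_0+3\Pi})(z+sv_\tau)\,ds,$$
and the right side is constant in the direction $v_\tau$. Moreover
$$(\E^i\phi_\tau)^q\le(\E^i|\phi_\tau|_q)^{q-1}\,\E^i\big(|\phi_\tau|_q^{1-q}\phi_\tau^q\big).$$
Apply Theorem \ref{thm:guth} in coordinates that make $\Pi$ a unit cube. Since $r/n\le q/d$, we get
$$\frac1{|\Pi|}\int_{z_0+\Pi}\prod_i(\E^i\phi_\tau)^{\frac rn}\lesssim\prod_i(\E^i|\phi_\tau|_q)^{\frac rn}\le\prod_i(\E^i|\phi_\tau|_1)^{\frac{(1-\kappa)r}n}(\E^i|\phi_\tau|_r)^{\frac{\kappa r}n}.$$
By \eqref{orth} along an ellipsoid comparable to $\Pi$, we have $|\phi_\tau|_1\lesssim F_{\tau,\ell''}*\mu_\tau(z_0)$ for a probability measure $\mu_\tau$ independent of $z_0$. Integrating in $z_0$ and using H\"older proves \eqref{inflate}.

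\emph{Step 3: iteration.} By the assumption on $\ell_m=\sigma$, applying \eqref{inflate} $j$ times takes us from $\ell$ to $\sigma$. Sum over the tuples in \eqref{multilin} using H\"older and $\sum\prod w_{\tau_i}\,\cB(\ell')\le n\cE(\ell')$. As $\cE(\sigma)\le1$, this gives
$$\Lambda^r\int y^r\lesssim K^{C+\alpha m(1-(1-\kappa)^j)},$$
with $C$ independent of $j$. Since $\kappa<\frac12$, we can fix $j$ with $\alpha_02^{j-1}(1-\kappa)^j\ge C+1$.
\end{proof}

When the ratios grow fast, we show that $f$ is essentially supported on a very thin set. Some thinness is forced whenever the complexity drops, precisely because $\alpha>0$. In what follows, a \emph{cell} is a dyadic cube in $\R^n$.

\begin{lemma}\label{lem:thin}
Let $\rho\ge\ell\ge\ell'\ge\sigma$ and let $\Lambda$ be large. Assume that $\Theta_\ell$ has complexity at most $M_1$, that the leaves inside each $\ell$-cube have complexity at most $M_2$, and that those inside each $\ell'$-cube have complexity at most $M_2/\Lambda$. Then there is a union $\Omega$ of cells of side $1/\ell$ with
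$$\int_{\R^n\setminus\Omega}|f|^{2r}\lesssim\Lambda^{-c}(M_1M_2)^\alpha$$
and with the following properties.

(i) $\Omega$ has density $O(\Lambda^{-c})$ in each cell of side $1/\ell'$.

(ii) If the configuration is $\eta$-spread at scale $\rho$, then $\Omega$ has density $O(\Lambda^C\eta^c)$ in each cell of side $R=1/(\rho\ell')$.
\end{lemma}
\begin{proof}
Let $\lambda=\Lambda^{\alpha/r}$ and $\omega_R=R^{-n}(1+|\cdot|/R)^{-2n}$. Define the $\tau$-weights
$$a_\tau=(F_\tau^r*\omega_R)^{1/r},\qquad N_\tau=\lambda F_{\tau,\ell'}+a_\tau,\qquad V_\tau=\min(1,F_\tau/N_\tau).$$
We have $F_\tau V_\tau^{-\beta}\le F_\tau+N_\tau$, and $\E_\ell\int(F_\tau+N_\tau)^r\lesssim\cE(\ell)+\Lambda^\alpha\cE(\ell')\lesssim M_2^\alpha$. With $G=\E_\ell V_\tau$, the hypothesis $W(\alpha)$ for $\Theta_\ell$ gives
$$\int|f|^{2r}G^{-\beta r}\lesssim(M_1M_2)^\alpha.$$
Let $\Omega$ be the union of the cells of side $1/\ell$ that meet $\{G\ge\lambda^{-1/2}\}$. The estimate outside $\Omega$ follows, and $G\gtrsim\lambda^{-1/2}$ on $\Omega$. By \eqref{low}, the average of $G$ over a cell of side $1/\ell'$ is $O(1/\lambda)$. This proves (i).

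For (ii), let $B$ be a cell with side $R$ and center $z_B$. Let $h_\tau$ be the band-limited version of the $T_{\tau,\ell'}$-regular function $(\lambda F_{\tau,\ell'}+a_\tau(z_B))^{-1}$, and let
$$\Phi_\tau(z)=\psi((z-z_B)/R)\,F_\tau(z)h_\tau(z).$$
Its spectrum is in \eqref{cone}, and $\|\Phi_\tau\|_r^r\lesssim|B|$. We have $\E_\ell\Phi_\tau\gtrsim G$ on $B$, while $|P_{\ell'}\Phi_\tau|\lesssim1/\lambda$ by \eqref{low}. Hence $|\E_\ell(1-P_{\ell'})\Phi_\tau|\gtrsim\lambda^{-1/2}$ on $\Omega\cap B$. Lemma \ref{lem:avg} gives $|\Omega\cap B|\lesssim\lambda^{r/2}\eta^c|B|$.
\end{proof}

Thin enough sets are negligible. Indeed, suppose that $\Theta$ has complexity at most $M$ and that $\Omega$ has density at most $\mu$ in each cell of side $1/\sigma$. The $F_\theta$ are essentially constant on these cells, so \eqref{point} with $\ell=\sigma$ gives
\begin{equation}\label{thin}
\int_\Omega|f|^{2r}\lesssim1+M^C\mu.
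\end{equation}

\begin{proposition}\label{prop:chain}
There are $L$, $\Delta$ and $c>0$ such that $\int|f|^{2r}\lesssim K^{\alpha L-c}$ for each chain of length $L$.
\end{proposition}
\begin{proof}
Let $m$ be as in Proposition \ref{prop:doubling}, let $k$ be a large integer and $L=5mk$. Write $s_i=\log(\ell_{i-1}/\ell_i)$.

Suppose that $s_i+\dots+s_{i+m-2}\le2ms_i$ for some $2\le i\le L-m$. Then Proposition \ref{prop:doubling} applies to the $\ell_{i+m-2}$-cubes inside each $\ell_{i-2}$-cube. Using \eqref{mult} and $U(\alpha)$ for the remaining scales, we get the bound $K^{\alpha(L+4\Delta)-c}$. This suffices if $\Delta$ is small.

Otherwise, for each $2\le i\le L-m$ there is $i'\in(i,i+m]$ with $s_{i'}\ge2s_i$. Start from the $i\in[2,k+1]$ with the largest $s_i$ and apply this $3k$ times. Keep every other one of the last $2k$ indices. We obtain a set $I\subset[k+3,L]$ of $k$ indices, any two of which differ by at least $2$, such that $s_i\ge s_2+\dots+s_{k+1}$ for $i\in I$.

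At a cost of $K^{\alpha(1+\Delta)}$ we may work inside one $\ell_1$-cube. Rescale it, keeping the indices, so that $\ell_1=1$. With $\rho=\ell_{k+1}$ we now have $\ell_i\le\rho\ell_{i-1}$ for $i\in I$. Let $\eta=K^{-k/2}$. The family $S'$ in \eqref{greedy} contributes $O(K^{\alpha(L-1-k/2+\Delta)})$, so we may assume that the configuration is $\eta$-spread at scale $\rho$.

For $i\in I$ apply Lemma \ref{lem:thin} with $\ell=\ell_{i-2}$, $\ell'=\ell_{i-1}$ and $\Lambda=K$. The resulting set $\Omega_i$ is a union of cells of side $1/\ell_{i-2}$, and has density $O(K^{C-ck})$ in each cell of side $1/\ell_i$. These ranges of scales do not overlap. So $\Omega=\bigcap_{i\in I}\Omega_i$ has density $O(K^{k(C-ck)})$ in each cell of side $1/\sigma$. By \eqref{thin},
$$\int|f|^{2r}\lesssim K^{\alpha(L-1+2\Delta)-c}+1+K^{5Cmk+k(C-ck)},$$
with $c,C,m$ independent of $k$. Choose $k$ so that the last exponent is negative, and then $\Delta$ small.
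\end{proof}

\section{Proof of Proposition \ref{prop:B}}\label{s:B}

Fix $L$ and $\Delta$ as in Proposition \ref{prop:chain}. Let $\Theta$ have complexity at most $M=K^L$, witnessed by $\pi$ with $\pi([0,1)^d)=M$. We cut $\Theta$ into a few chains and a negligible remainder, selecting one scale at a time.

\begin{lemma}\label{lem:uniform}
There is $\epsilon_0>0$ such that the following holds for $0<i<L$ and $2\le J\le K^{\epsilon_0}$. Each subfamily of $\Theta$ splits into a remainder $S$ with $\int|f_S|^{2r}\lesssim J^{1-r}M^\alpha$ and $O(J)$ other families. For each of the latter there is a side $\ell$ such that all its leaves satisfy
$$K^{L-i-\Delta}\le\pi(\theta^\ell)\le K^{L-i}.$$
\end{lemma}
\begin{proof}
Write $M'=K^{L-i}$. The leaves with $\pi(\theta)>M'$ have complexity at most $M/K$, and we put them in the remainder. For the other leaves let $t_\theta<1$ be the largest side $\ell$ with $\pi(\theta^\ell)\le M'$.

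Choose greedily $O(J)$ sides $1=\rho_0>\rho_1>\cdots$, ending with $\sigma$, such that for each $a$ either $\rho_a=2\rho_{a+1}$, or the leaves with $\rho_a>t_\theta\ge\rho_{a+1}$ have mass at most $1/J$. Among the leaves with $\rho_a>t_\theta\ge\rho_{a+1}$, those with $\pi(\theta^{\rho_{a+1}})\ge M'K^{-\Delta}$ form one of the required families. The others form a family $S_a$ on which
$$\pi(\theta^{\rho_a})>M',\qquad\pi(\theta^{\rho_{a+1}})<M'K^{-\Delta}.$$
We show that all the $S_a$ can go in the remainder.

If $\rho_a=2\rho_{a+1}$, the leaves of $S_a$ inside a $\rho_a$-cube have complexity at most $2^dM'K^{-\Delta}$. Then $\int|f_{S_a}|^{2r}\lesssim K^{-\alpha\Delta}M^\alpha$ by \eqref{mult}. The sum of $O(J)$ such functions is acceptable if $\epsilon_0$ is small.

Let $g$ be the sum of the remaining $f_{S_a}$. These families have $w_{S_a}\le1/J$. Split each of them into $O(\log M)$ classes on which $\pi(\theta^{\rho_a})\sim M_2$. Apply Lemma \ref{lem:thin}(i) to each class, with $\ell=\rho_a$, $\ell'=\rho_{a+1}$, $M_1\sim M/M_2$ and $\Lambda=K^\Delta$. Let $\Omega_a$ be the union of the resulting sets. It is a union of cells of side $1/\rho_a$, it has density $O(K^{-c\Delta})$ in each cell of side $1/\rho_{a+1}$, and
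$$\int_{\R^n\setminus\Omega_a}|f_{S_a}|^{2r}\lesssim K^{-c\Delta}M^\alpha.$$
The set $\Omega$ of points lying in at least $k$ of the $\Omega_a$ has density $O_k((JK^{-c\Delta})^k)$ in each cell of side $1/\sigma$. For $\epsilon_0\le c\Delta/2$ and a fixed large $k$, \eqref{thin} gives $\int_\Omega|g|^{2r}\lesssim1$. Outside $\Omega$,
$$|g|\le k\max_a|f_{S_a}|+\sum_a|f_{S_a}|1_{\R^n\setminus\Omega_a}.$$
The first term contributes $O(J^{1-r}M^\alpha)$ by \eqref{small}. The second contributes $O(J^{2r}K^{-c\Delta}M^\alpha)$, which is smaller if $\epsilon_0$ is small.
\end{proof}

Apply the lemma for $i=1,\dots,L-1$ in turn, with $J=J_i=K^{\epsilon_i}$, to all the families produced at the previous step other than the remainders. Each final family is a chain of length $L$. By Proposition \ref{prop:chain} and the triangle inequality,
$$M^{-\alpha}\int|f|^{2r}\lesssim\sum_{i=1}^{L-1}(J_1\cdots J_{i-1})^{2r}J_i^{1-r}+(J_1\cdots J_{L-1})^{2r}K^{-c}.$$
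Choose $\epsilon_{L-1}$ small, then $\epsilon_{L-2}$ much smaller, and so on. The right side is then $O(M^{-c'})$, with $c'>0$ depending only on $d,r,\beta,\alpha_0$. This proves Proposition \ref{prop:B}, and with it \eqref{Meps}.\qed

\section{Proof of Theorem \ref{thm:weighted}}\label{s:final}

We return to weighted configurations. If a configuration is $\eta$-spread at scale $\ell$, then
\begin{equation}\label{square}
\int(\E_\ell X_\tau)^r\lesssim\eta^c\cE(\ell)+\cE(\sigma).
\end{equation}
Indeed, let $\Phi_\tau\sim X_\tau$ be the product of $F_\tau$ with the band-limited version of the $T_{\tau,\sigma}$-regular function $V_\tau^{-\beta}$. Lemma \ref{lem:avg}, with $\rho=\ell$ and $\ell'=\sigma$, handles $\E_\ell(1-P_\sigma)\Phi_\tau$. For the rest, \eqref{low} and \eqref{hold} give
$$|P_\sigma\Phi_\tau|^r\lesssim(V_\tau^{-\beta}F_{\tau,\sigma})^r\le w_\tau^{-1}\sum_{\theta\subset\tau}w_\theta X_\theta^r.$$

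Fix $A$ and $\sigma_0>0$. Let $D\ge1$ be the smallest number that bounds the constant of every family with $\sigma\ge\sigma_0$. Consider such a configuration with $\cE(\sigma)=1$, and let $\eta>0$ be small.

Find the smallest side $\ell\ge\sigma$ for which the $\ell$-cubes meeting some hyperplane have mass greater than $\eta$. Set $t_\theta=\ell$ for the leaves in these cubes and remove them. Repeat with the remaining leaves for as long as possible, which is at most $1/\eta$ times. Set $t_\theta=1$ for the leaves that are left.

The hypothesis of Lemma \ref{lem:scale} holds with $K=1/\eta$. Moreover, if $\ell>\sigma$ then $\{t_\theta\ge\ell\}$ is $\eta$-spread at scale $\ell/2$, hence $O(\eta)$-spread at scale $\ell$. Define $S'(\ell)$ and $S''(\ell)$ by applying \eqref{greedy} to $\{t_\theta\ge\ell\}$ at scale $\ell$, with $\eta^{C_1}$ in place of $\eta$.

For $S\subset S''(\ell)$, by \eqref{square},
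$$K^C\int(\E_\ell^SX_\tau)^r\lesssim\eta^{cC_1-C}D+\eta^{-C}.$$
Fix $C_1$ with $cC_1\ge C+1$.

For $S\subset S'(\ell)$, the family $S_\ell$ has complexity at most $\eta^{-C_1}$. If $\ell=\sigma$ then $\int Y_S^r\le C_\eta$ by \eqref{crude}. If $\ell>\sigma$, use Lemma \ref{lem:moment} with $\gamma=1$ and with $\beta'$ so small that $r_1<r_d$. By \eqref{Meps} we have $D_1\lesssim_\epsilon\eta^{-\epsilon}$. Together with \eqref{square} this gives
$$\int Y_S^r\lesssim_\epsilon\Lambda^{r-r_1}\eta^{-\epsilon}D+\Lambda^r(\eta^cD+1).$$
Take $\Lambda=\eta^{-c/(2r)}$ and then $\epsilon$ small. Lemma \ref{lem:scale} now yields
$$D\le\tfrac12D+O(\eta^{c'}D)+C_\eta$$
for some $c'>0$. For a small fixed $\eta$ we get $D=O(1)$, uniformly in $\sigma_0$. This closes the induction on $d$.\qed

\section{The supercritical range}\label{s:super}

There are no weights in this section. Write $N=1/\sigma=\delta^{-1/2}$. Suppose for now that $|u_\theta|\le1$ for all $\theta$, and let $\m=\E_\sigma\int|u_\theta|^2$. By Cauchy--Schwarz, any $k$ leaves contribute at most $k^{1/2}$ to $|f|$. In particular $|f|^2\le N^d$, so the subcritical estimate implies
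\begin{equation}\label{crit}
\int|f|^{2r_d}\lesssim_\epsilon N^\epsilon\m.
\end{equation}
We show that for values close to the maximum, the loss depends only on how close they are.

\begin{proposition}\label{prop:large}
Let $|u_\theta|\le1$ and $K\ge2$. Let $Z$ be a $1$-separated set on which $|f|\ge\lambda:=(N^d/K)^{1/2}$. Then
$$\#Z\lesssim_\epsilon K^{r_d+\epsilon}N^{-d-2}\m.$$
\end{proposition}

We need two standard devices. First, if $g$ has spectrum within $O(\ell)$ of $P^{n-1}$, the Stein--Tomas theorem gives
$$\|g\|_{l^{2r_d}(Z)}\lesssim\|g\|_{2r_d}\lesssim\ell^{1/2}\|g\|_2.$$
Apply this after multiplying by $\psi(\ell(\cdot-z))$. For each $\mathcal S\subset\Theta_\ell$ and each $z$ we get
\begin{equation}\label{ST}
\sum_{z'\in Z\cap B(z,1/\ell)}\Big|\sum_{\tau\in\mathcal S}f_\tau(z')\Big|^{2r_d}\lesssim\ell^{-d-2}\sum_{\tau\in\mathcal S}w_\tau F_\tau(z)^{r_d}.
\end{equation}
Taking $\ell=\sigma$ shows that
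\begin{equation}\label{local}
\#(Z\cap B(z,N))\lesssim K^{r_d}.
\end{equation}

Second, given a $\theta$-weight $h$ and an interval $I$, define the cutoff to $\{h\in I\}$ by
$$\chi(z)=\sum_{k\in\Z^n:\ h(T_\theta^{-1}k)\in I}\psi(T_\theta z-k).$$
Then $0\le\chi\le1$ and $u_\theta\chi$ is adapted to $\theta$. If $h(z)$ differs from each point of $I$ by a factor of at least $\mu$, then $\chi(z)\lesssim_b\mu^{-b}$ for all $b$.

\begin{proof}[Proof of Proposition \ref{prop:large}]
Whenever $N\lesssim K^{O(1)}$ the result follows from \eqref{crit}. So we may assume that the sides $\ell$ below are at most $1$.

\emph{Step 1: a polynomial bound.} We claim that
\begin{equation}\label{poly}
\#Z\lesssim K^CN^{-d-2}\m.
\end{equation}
The leaves with $w_\theta>4KN^{-d}$ contribute at most $\lambda/2$ to $|f|$, and we discard them. The rest are $O(K\ell)$-spread at each scale $\ell$. Take $\ell\sim C_4K/N$, with $C_4$ a large constant. Since $|f|^2\lesssim\ell^{-d}\E_\ell F_\tau$, we have $\E_\ell F_\tau\gtrsim C_4$ on each cell of side $1/\ell$ that meets $Z$. On the other hand $|P_\sigma F_\tau|\lesssim1$, by \eqref{low}. By Lemma \ref{lem:avg} with $r=2$, these cells have total measure
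$$\lesssim K\ell\,\E_\ell\int F_\tau^2\lesssim K\ell(\ell N)^d\m.$$
So there are $O(K^CN^{-d-2}\m)$ of them, and \eqref{poly} follows from \eqref{local}.

\emph{Step 2: removing the crowded tubes.} The $\theta$-weight
$$\nu_\theta(z)=\sum_{z'\in Z}(1+|T_\theta(z-z')|)^{-2n}$$
has integral $O(N^{d+2}\#Z)$. Let $\chi_\theta$ be the cutoff to $\{\nu_\theta\ge K_1\}$. Then $\int|u_\theta\chi_\theta|^2\lesssim N^{d+2}\#Z/K_1$. Let $K_1$ be a large multiple of $K^C$. By \eqref{poly}, we have $|\sum\sqrt{w_\theta}u_\theta\chi_\theta|\ge\lambda/2$ at no more than half of the points of $Z$. Discard these points, and replace $u_\theta$ with $u_\theta(1-\chi_\theta)$. Now $|f|\ge\lambda/2$ on $Z$, and $|u_\theta|\lesssim K_1/\nu_\theta$.

\emph{Step 3: most thin tubes contain no distant point of $Z$.} Let $K_2$ be a large multiple of $KK_1$, and let the dyadic number $R$ be a large multiple of $KK_2$. Fix a large integer $k$ and a point $z\in Z$. By \eqref{local} there is $\ell=R^j/N$, with $1\le j\le k$, such that
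\begin{equation}\label{gap}
\#(Z\cap B(z,R/\ell))\lesssim K^{r_d/k}\,\#(Z\cap B(z,1/\ell)).
\end{equation}
Call a leaf light if $\nu_\theta(z)\le K_2$. On $B(z,N)$, the sum of $\sqrt{w_\theta}|u_\theta|$ over the other leaves is $O(N^{d/2}K_1/K_2)$, hence at most $\lambda/8$.

Say that $z'\in Z$ blocks the $\ell$-cube $\tau$ if $|z'-z|\ge R/\ell$ and $|T_\tau(z'-z)|\le1$. Writing $z'-z=(x,t)$, we then have $R/\ell\lesssim|t|\le\ell^{-2}$. Also, $\tau$ lies in a ball $b(z')\subset\R^d$ with center $-x/(2t)$ and radius $\sim1/(\ell|t|)$. Consider only those $z'$ that block a cube containing a light leaf. The dilated balls $Rb(z')$ lie in a bounded set, and we claim that their overlap is $O(K_2)$.

Indeed, given $\xi$, take the smallest of the dilated balls that contain $\xi$, and a light leaf $\theta$ inside it. Each $z'$ with $\xi\in Rb(z')$ then satisfies $|x+2tc_\theta|\lesssim R/\ell\le N$ and $|t|\le N^2$. Thus $|T_\theta(z'-z)|\lesssim1$, and there are $O(\nu_\theta(z))=O(K_2)$ such $z'$.

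It follows that the blocked cubes containing a light leaf have total volume $O(K_2R^{-d})$. So their leaves contribute at most $\lambda/8$ to $|f|$. Altogether, the sum of $f_\tau$ over the unblocked cubes has modulus at least $\lambda/4$ on $Z\cap B(z,1/\ell)$.

\emph{Step 4: summation.} Let $m_\tau(z)=\#\{z'\in Z:|T_\tau(z'-z)|\le1\}$. For unblocked $\tau$, this is at most the left side of \eqref{gap}. So \eqref{ST} gives
$$\lambda^{2r_d}\lesssim K^{r_d/k}\,\ell^{-d-2}\,\E_\ell\frac{F_\tau(z)^{r_d}}{m_\tau(z)}.$$
Tiling $\R^n$ with translates of a small multiple of $T_\tau^{-1}[0,1)^n$ shows that
$$\sum_{z\in Z}F_\tau(z)^{r_d}/m_\tau(z)\lesssim\ell^{d+2}\int F_\tau^{r_d}.$$
By the rescaled version of \eqref{crit}, $\E_\ell\int F_\tau^{r_d}\lesssim_{\epsilon'}R^{k\epsilon'}\m$. Summing over $z$ and over the $k$ possible values of $\ell$, we obtain
$$\lambda^{2r_d}\#Z\lesssim K^{r_d/k}R^{k\epsilon'}\m.$$
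Recall that $R\lesssim K^C$ and $\lambda^{2r_d}=N^{d+2}K^{-r_d}$. Choose $k$ large and then $\epsilon'$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} for $p>p_n$]
Let $r>r_d$, and let the $u_\theta$ be arbitrary adapted functions. For dyadic $a$ let $\chi_{\theta,a}$ be the cutoff to $\{a\le F_\theta<2a\}$, and put
$$g_a=\sum_\theta\sqrt{w_\theta}\,u_\theta\chi_{\theta,a},\qquad\m_a=a^{-1}\E_\sigma\int|u_\theta\chi_{\theta,a}|^2.$$
Then $f=\sum_ag_a$ and $|u_\theta\chi_{\theta,a}|^2\lesssim a\min(F_\theta/a,a/F_\theta)^{r+1}$. Hence $|g_a|^2\lesssim aN^d$ and $\sum_aa^r\m_a\lesssim\E_\sigma\int F_\theta^r$.

If $|f|^2>C_\epsilon sN^d$ at some point, then $|g_a|^2\ge(s/a)^\epsilon sN^d$ there for some $a\ge s$. Apply Proposition \ref{prop:large} with $K\sim(a/s)^{1+\epsilon}$ to a maximal $1$-separated subset of this level set. Summing over dyadic $s$,
$$\int|f|^{2r}\lesssim N^{dr-d-2}\sum_a\sum_{s\le a}s^r(a/s)^{(1+\epsilon)(r_d+\epsilon)}\m_a\lesssim N^{dr-d-2}\,\E_\sigma\int|u_\theta|^{2r},$$
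provided that $(1+\epsilon)(r_d+\epsilon)<r$. It remains to choose $w_\theta$ proportional to $\|f_\theta\|_p^2$, and to note that $N^{(dr-d-2)/p}=\delta^{-\frac{n-1}4+\frac{n+1}{2p}}$.
\end{proof}

Our argument gives no useful control on $C_{n,p}$ as $p\to p_n$, and it does not determine the size of the unavoidable loss at the critical index.

\begin{question}
Is it true that $\Dec(\delta,p_n)\sim(\log\frac1\delta)^{1/p_n}$?
\end{question}

\end{document}
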